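\documentclass{amsart}
\usepackage{amssymb,amsmath}
\usepackage[colorlinks]{hyperref}

\newtheorem{THM}{Theorem}[section]
\newtheorem{prop}[THM]{Proposition}
\newtheorem{lemma}[THM]{Lemma}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Completely reducible fibers and a trace inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short elementary proof of the theorem of Pereira and Yuzvinsky
on completely reducible fibers of pencils of hypersurfaces on $\mathbb P^n$.
The proof yields sharp bounds. In particular a pencil with three such fibers
is a linear pull-back from $\mathbb P^3$. The case of equality shows that a
pencil with exactly four of them comes from the Hesse pencil.
\end{abstract}

\maketitle

\section{Introduction}

In this paper we bound the number $k$ of products of linear forms in a pencil
of hypersurfaces on $\mathbb P^n$ whose generic fiber is irreducible. Pereira
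and Yuzvinsky \cite[Theorem 2.1]{PY} proved that the pencil is a linear
pull-back from $\mathbb P^1$ if $k>5$, from $\mathbb P^2$ if $k>3$, and from
$\mathbb P^4$ if $k>2$. We deduce all three statements from the single
inequality
\[
(k-2)(r-2)\le 2,
\]
where $r$ is the dimension of the span of the linear factors. In fact the
inequality gives more (Theorem \ref{T:main}): one can replace $k>5$ by $k>4$,
and $\mathbb P^4$ by $\mathbb P^3$.

The proof in \cite{PY} attaches a foliation to the pencil and shows that its
Gauss map is dominant, by an induction that uses blow-ups and the
correspondence between pencils and multinets from \cite{FY}. The bounds then
come from the linear factors of the Jacobian. The improvement to $k>4$ is
known. It is due to Stipins \cite{St} for nets and to Yuzvinsky \cite{Yu} in
general, and it rests on a separate study of Hessians and on Max Noether's
theorem. We are not aware of an earlier proof of the improvement to
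$\mathbb P^3$.

Our proof needs none of these tools. It uses unique factorization, the
existence of a minimum on a compact set, and linear algebra. We choose a
Hermitian metric for which the orthogonal projections onto the linear factors
add up to a scalar. Then we estimate one sum of squared inner products from
above and from below.

The closest earlier argument is that of de Borbon and Panov
\cite[Section 3]{BP}. They prove a Miyaoka--Yau type inequality for stable
weighted arrangements by choosing such a metric and applying the Welch bound
\cite{We} at the flats of codimension two. A related combination of scaling and
traces gives the proof of Kelly's theorem in \cite{DSW}. We add two
observations to this scheme. First, the arrangement of a pencil with $k,r\ge3$
is always stable. Second, one should sum only over pairs of factors from
different fibers, and apply the Welch bound to each fiber as well. The existence
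of the metric for stable configurations is a case of the Kempf--Ness theorem
\cite{KN}, also known from the work of Barthe \cite{Ba} and Forster \cite{Fo}.
We prove it directly, so that no cited result is needed.

The proof occupies sections \ref{S:2}--\ref{S:4}. The other two sections are
complements. In section \ref{S:5} we show that equality for $k=4$ forces the
Hesse pencil (Theorem \ref{T:hesse}), which answers the problem posed at the
end of \cite{Yu}. For nets, Bassa and Ki\c{s}isel \cite{BK} announced this
result with an argument based on signatures of branched covers; the survey
\cite[Remark 4.10]{Fa} still lists the statement as a conjecture. In section
\ref{S:6} we recall the examples showing that the bounds are sharp.

\section{The main theorem and its reduction}
\label{S:2}

\subsection{Statement}
Let $\mathcal P=\{aF+bG\mid[a:b]\in\mathbb P^1\}$, where
$F,G\in\mathbb C[x_0,\ldots,x_n]$ are non-proportional forms of degree $d>0$.
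A fiber $aF+bG$ is \emph{completely reducible} if it is a product of linear
forms, possibly with repetitions. The pencil is a \emph{linear pull-back} of a
pencil on $\mathbb P^s$ if $F$ and $G$ can be written as polynomials in at most
$s+1$ linear forms.

\begin{THM}\label{T:main}
Suppose that the generic fiber of $\mathcal P$ is irreducible.
\begin{enumerate}
\item If $\mathcal P$ has at least five completely reducible fibers then it is
a pencil of hyperplanes.
\item If it has at least four then it is a linear pull-back of a pencil on
$\mathbb P^2$.
\item If it has at least three then it is a linear pull-back of a pencil on
$\mathbb P^3$.
\end{enumerate}
\end{THM}

\subsection{Reduction to the choice of a metric}
From now on the generic fiber is irreducible and $F_1,\ldots,F_k$, with
$k\ge3$, are distinct completely reducible fibers, not necessarily all of them.
Any two of them generate $\mathcal P$ and are therefore relatively prime. Write
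\[
F_i=\prod_{\alpha\in\mathcal A_i}\alpha ,
\]
where $\mathcal A_i$ is a list of $d$ linear forms, called a \emph{class}. A
multiple factor is listed as many times as it occurs, and all sums and counts
below include these repetitions. Members of different classes are never
proportional.

Let $\mathcal A$ be the list of all $N=kd$ factors, let $V$ be its linear span,
and put $r=\dim V\ge2$. Thus $\mathcal P$ is a linear pull-back from
$\mathbb P^{r-1}$. For a subspace $W\subset V$ denote by $m_i(W)$ the number of
members of $\mathcal A_i$ in $W$, and put $m(W)=\sum_i m_i(W)$. We call $W$
\emph{mixed} if it contains members of at least two classes. The letter $L$
always stands for a mixed subspace of dimension two.

Given a Hermitian metric on $V$, let $P_\alpha$ be the orthogonal projection
onto $\mathbb C\alpha$, so that
$\tr(P_\alpha P_\beta)=|\langle\alpha,\beta\rangle|^2/(|\alpha|^2|\beta|^2)$.
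The metric is \emph{balanced} if
\[
\sum_{\alpha\in\mathcal A}P_\alpha=\frac Nr\,I .
\]
We will use two facts.

\smallskip
(i) \emph{If $W$ is mixed then $m_1(W)=\cdots=m_k(W)$.}

This is Lemma \ref{L:match}(b) below. For $W=L$ we denote the common value by
$m_L$.

\smallskip
(ii) \emph{If $T$ is a sum of $b\ge1$ projections $P_\alpha$ with all $\alpha$
in a subspace $W$, then}
\[
\frac{b^2}{\dim W}\le\tr (T^2)\le b^2 .
\]

Indeed, $T$ vanishes on $W^\perp$, and its eigenvalues on $W$ are nonnegative
with sum $b$. Equality holds on the left only if $T$ is scalar on $W$. It holds
on the right only if $T$ has rank one, that is, if all the $\alpha$ are
proportional.

\begin{prop}\label{P:red}
Suppose that $V$ has a balanced metric whenever $r\ge3$. Then
$(k-2)(r-2)\le2$ and Theorem \ref{T:main} holds.
\end{prop}

\begin{proof}
The inequality is trivial for $r=2$, so let $r\ge3$ and fix a balanced metric.
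For a subspace $W$ let $T_{i,W}$ be the sum of the $P_\alpha$ over the members
of $\mathcal A_i$ in $W$, and put $T_W=\sum_iT_{i,W}$. Consider
\[
S(W)=\sum_{i\ne j}\tr(T_{i,W}T_{j,W})=\tr (T_W^2)-\sum_i\tr (T_{i,W}^2) .
\]
This is the sum of $\tr(P_\alpha P_\beta)$ over the ordered pairs of factors
that lie in $W$ and belong to different classes. Two factors from different
classes lie in exactly one $L$, namely their span. Hence
\[
S(V)=\sum_LS(L)\qquad\text{and}\qquad\sum_Lm_L^2=d^2,
\]
where the second equality counts $\mathcal A_1\times\mathcal A_2$. Since
$T_V=\frac{kd}{r}I$, property (ii) gives
\begin{equation}\label{E:two}
S(V)\le\frac{(kd)^2}{r}-k\,\frac{d^2}{r},
\qquad
S(L)\ge\frac{(km_L)^2}{2}-k\,m_L^2 .
\end{equation}
Summing over $L$ and dividing by $kd^2$ we get
\begin{equation}\label{E:main}
\frac{k-2}{2}\le\frac{S(V)}{kd^2}\le\frac{k-1}{r},
\end{equation}
whence $(k-2)(r-2)\le2$.

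Taking $k=3,4,5$ we find $r\le4$, $r\le3$, $r=2$ respectively. If $r=2$ then
every fiber is a binary form and so splits into linear factors. As the generic
fiber is irreducible, this means that $d=1$.
\end{proof}

It remains to prove (i) and to construct the metric.

\section{The multinet property and stability}
\label{S:3}

Part (b) of the next lemma is the multinet property of \cite{FY}, in the form
given in \cite[Section 3]{PY}. Matching factors modulo a linear form, and the
doubling argument that follows, are familiar from rank bounds for depth three
identities; see \cite{SS}.

\begin{lemma}\label{L:match}
{\rm(a)} Let $i,j,l$ be distinct and $\alpha\in\mathcal A_l$. There is a
bijection $\sigma:\mathcal A_j\to\mathcal A_i$ such that
$\mathbb C\alpha+\mathbb C\sigma(\beta)=\mathbb C\alpha+\mathbb C\beta$ for all
$\beta\in\mathcal A_j$.

{\rm(b)} If $W$ is mixed then $m_1(W)=\cdots=m_k(W)$.
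\end{lemma}

\begin{proof}
(a) We have $F_l=aF_i+bF_j$ with $ab\ne0$. So $F_i$ and $F_j$ have proportional
images in the polynomial ring $\mathbb C[x_0,\ldots,x_n]/(\alpha)$. These images
are nonzero, and unique factorization matches their linear factors up to
constants.

(b) If $W$ contains $\alpha\in\mathcal A_l$, then $\beta\in W$ if and only if
$\sigma(\beta)\in W$. Thus the numbers $m_i(W)$ with $i\ne l$ coincide. This
applies to two values of $l$, and $k\ge3$.
\end{proof}

\begin{prop}\label{P:stable}
If $r\ge3$ and $W\subset V$ has dimension $s$ with $0<s<r$, then $m(W)<sN/r$.
\end{prop}

\begin{proof}
We may assume that $m(W)>0$. We claim that there is a factor $\alpha\notin W$
such that $W'=W+\mathbb C\alpha$ satisfies $m(W')\ge2m(W)$.

If $W$ meets only one class, take $\alpha$ from another class. Then $W'$ is
mixed, and $m(W')\ge k\,m(W)$ by Lemma \ref{L:match}(b).

If $W$ is mixed, take any factor $\alpha\notin W$, say $\alpha\in\mathcal A_1$,
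and let $\sigma:\mathcal A_3\to\mathcal A_2$ be as in Lemma \ref{L:match}(a).
Let $\beta\in\mathcal A_3$ lie in $W$. The plane
$\mathbb C\alpha+\mathbb C\beta$ meets $W$ in $\mathbb C\beta$, and
$\sigma(\beta)\notin\mathbb C\beta$. So $\sigma(\beta)\in W'\setminus W$.
Therefore $m_2(W')\ge m_2(W)+m_3(W)$, and the claim follows from Lemma
\ref{L:match}(b).

Applying the claim $r-s$ times gives $N\ge2^{r-s}m(W)$. Finally
\[
s\,2^{r-s}\ge s(1+r-s)=r+(s-1)(r-s)\ge r .
\]
The first inequality is strict if $r-s\ge2$ and the last one if $s\ge2$. One of
these cases occurs because $r\ge3$.
\end{proof}

\section{Balanced metrics}
\label{S:4}

We obtain the metric in the usual way \cite{KN}, by minimizing the product of
the lengths of the factors.

\begin{prop}\label{P:metric}
If $r\ge3$ then $V$ has a balanced metric.
\end{prop}

\begin{proof}
Start with any Hermitian metric and put
\[
\Phi(g)=\sum_{\alpha\in\mathcal A}\log|g\alpha|,\qquad g\in SL(V).
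\]
We first show that $\Phi$ attains its minimum. Given $g$, choose a basis
$\beta_1,\ldots,\beta_r$ of $V$ as follows. Let $W_s$ be the span of
$\beta_1,\ldots,\beta_s$, with $W_0=0$, and let $\beta_s$ be a member of
$\mathcal A$ outside $W_{s-1}$ for which $\ell_s=\log|g\beta_s|$ is least. Then
$\ell_1\le\cdots\le\ell_r$. Put $\Lambda=\ell_1+\cdots+\ell_r$. By Hadamard's
inequality
\[
e^\Lambda\ge|\det(g\beta_1,\ldots,g\beta_r)|=|\det(\beta_1,\ldots,\beta_r)|,
\]
the determinants being taken in an orthonormal basis. As $\mathcal A$ contains
only finitely many bases, $\Lambda$ has a lower bound independent of $g$.

A factor $\alpha\in W_t\setminus W_{t-1}$ satisfies
$\log|g\alpha|\ge\ell_t=\ell_1+\sum_{s<t}(\ell_{s+1}-\ell_s)$. Also
$r\,m(W_s)\le sN-1$ for $0<s<r$, by Proposition \ref{P:stable}. Summing over
$\alpha$ we obtain
\begin{align*}
r\,\Phi(g)&\ge rN\ell_1+\sum_{s=1}^{r-1}r\bigl(N-m(W_s)\bigr)(\ell_{s+1}-\ell_s)\\
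&\ge rN\ell_1+\sum_{s=1}^{r-1}\bigl((r-s)N+1\bigr)(\ell_{s+1}-\ell_s)\\
&=N\Lambda+\ell_r-\ell_1\ \ge\ (N-1/r)\Lambda+\ell_r .
\end{align*}
So $\ell_r$ is bounded above on the closed set $\{g\mid\Phi(g)\le\Phi(I)\}$.
Every $g$ in this set maps one of finitely many bases into a fixed ball. Hence
the set is compact and $\Phi$ has a minimum, say at $g_0$.

Now pass to the metric $\langle g_0u,g_0v\rangle$, and take lengths and
projections with respect to it. The operator
$X=\sum_\alpha P_\alpha-\frac NrI$ is self-adjoint of trace zero. Thus
$e^{tX}\in SL(V)$, and $\Phi(g_0e^{tX})=\sum_\alpha\log|e^{tX}\alpha|$ is
minimal at $t=0$. Differentiating there gives
\[
0=\sum_\alpha\frac{\langle X\alpha,\alpha\rangle}{|\alpha|^2}
=\sum_\alpha\tr(XP_\alpha)=\tr (X^2) .
\]
Therefore $X=0$.
\end{proof}

Together with Proposition \ref{P:red}, this completes the proof of Theorem
\ref{T:main}.

\section{Characterization of the Hesse pencil}
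\label{S:5}

For $k=4$ and $r=3$ the two ends of \eqref{E:main} agree, and this determines
the pencil. The conclusion of the first step below was obtained differently in
\cite{Yu}. The second step uses the constancy of the cross-ratio in a $4$-net
(cf.\ \cite{KNP}). The third uses the standard dimension count for mutually
unbiased bases (cf.\ \cite{WF}).

\begin{THM}\label{T:hesse}
A pencil of degree $d>1$ with irreducible generic fiber and four completely
reducible fibers is generated by $xyz$ and $x^3+y^3+z^3$ for some linearly
independent linear forms $x,y,z$.
\end{THM}

\begin{proof}
Since $d>1$ we have $r\ne2$, so $r=3$. Fix a balanced metric. All the
inequalities \eqref{E:two} are equalities. By (ii), $T_{i,V}=\frac d3I$ for
every $i$, each $T_L$ is scalar on $L$, and the members of one class that lie in
$L$ are proportional.

\smallskip
\emph{Step 1: all the $F_i$ are reduced and all $m_L=1$.}
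Every factor lying in $L$ has multiplicity $m_L$ in its fiber. So any two
factors from different classes have equal multiplicities, and all factors have
the same multiplicity $\mu$. Then $F_1$ and $F_2$ are $\mu$-th powers, and the
irreducibility of the generic fiber gives $\mu=1$.

\smallskip
\emph{Step 2: $\tr(P_\alpha P_\beta)=1/3$ for $\alpha,\beta$ in different
classes.}
Fix $L$ and let $\alpha_i$ be the factor of $F_i$ in $L$, scaled to length one.
Put $D_{ij}=|\det(\alpha_i,\alpha_j)|$, computed in an orthonormal basis of $L$,
so that $D_{ij}^2=1-\tr(P_{\alpha_i}P_{\alpha_j})$. On $L$ we have
$\sum_jP_{\alpha_j}=2I$. Multiplying by $P_{\alpha_i}$ and taking traces gives
\begin{equation}\label{E:D}
\sum_{j\ne i}D_{ij}^2=2,\qquad i=1,\ldots,4 .
\end{equation}
These equations imply $D_{12}=D_{34}$, $D_{13}=D_{24}$ and $D_{14}=D_{23}$.
Hence
\[
\frac{D_{13}^2}{D_{12}^2}=\frac{D_{13}D_{24}}{D_{12}D_{34}}
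\qquad\text{and}\qquad
\frac{D_{14}^2}{D_{12}^2}=\frac{D_{14}D_{23}}{D_{12}D_{34}}
\]
are absolute values of cross-ratios of $\alpha_1,\ldots,\alpha_4$ in
$\mathbb P(L)$.

Choose $p\in\mathbb C^{n+1}$ at which the forms in $L$ vanish and the factors
outside $L$ do not. Taking the differential at $p$ is a linear map that sends
each $F_i$ to a nonzero multiple of $\alpha_i$. So the cross-ratios above are
those of $F_1,\ldots,F_4$ in $\mathcal P$. In view of \eqref{E:D}, the $D_{ij}$
do not depend on $L$. Thus for $i\neq j$ the number $\tr(P_\alpha P_\beta)$ is
constant on $\mathcal A_i\times\mathcal A_j$. It equals its average
$\tr(T_{i,V}T_{j,V})/d^2=1/3$.

\smallskip
\emph{Step 3: $d=3$.}
Let $U_i$ be the real span of the operators $P_\alpha-\frac13I$ with
$\alpha\in\mathcal A_i$. By Step 2, the four spaces $U_i$ are pairwise
orthogonal for the trace form on the $8$-dimensional space of self-adjoint
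operators of trace zero. So we may assume that $\dim U_1\le2$. The $P_\alpha$
with $\alpha\in\mathcal A_1$ then span a real space of dimension at most three.

Since $T_{1,V}$ is invertible, $\mathcal A_1$ contains a basis $x,y,z$ of $V$.
The rank of $aP_x+bP_y+cP_z$ is the number of nonzero coefficients. Hence
$P_x,P_y,P_z$ form a basis of that real space and are the only projections of
rank one in it. As $F_1$ is reduced, $F_1=xyz$.

\smallskip
\emph{Step 4: the equations.}
Now $T_{i,V}=I$, so each class is an orthogonal basis of $V$. Scale $x,y,z$ to
length one. By Step 2 the factors of $F_2$ are proportional to forms $x+uy+vz$
with $|u|=|v|=1$. After multiplying $y$ and $z$ by constants of modulus one, one
of them is $x+y+z$. The other two are orthogonal to it, so they satisfy
$1+u+v=0$. This forces $(u,v)=(\zeta,\zeta^2)$ or $(\zeta^2,\zeta)$, where
$\zeta=e^{2\pi\sqrt{-1}/3}$. Both occur since $F_2$ is reduced. Thus $F_2$ is
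proportional to $x^3+y^3+z^3-3xyz$.
\end{proof}

\section{Examples and a question}
\label{S:6}

\subsection{Pencils on $\mathbb P^2$}
The Hesse pencil contains the four triangles $xyz$ and
$x^3+y^3+z^3-3\zeta^jxyz$, $j=0,1,2$. So five cannot be replaced by four in
Theorem \ref{T:main}(1), and $\mathbb P^2$ cannot be replaced by $\mathbb P^1$
in (2).

\subsection{Pencils on $\mathbb P^3$}
The pencils of \cite[Section 6.2]{PY} come from the identity
\[
(x_0^e-x_1^e)(x_2^e-x_3^e)-(x_0^e-x_2^e)(x_1^e-x_3^e)
+(x_0^e-x_3^e)(x_1^e-x_2^e)=0 .
\]
For $e\ge2$ they have $k=3$ and $r=4$, so Theorem \ref{T:main}(3) is sharp as
well. The same statement excludes the pencils on $\mathbb P^4$ whose existence
was left open in \cite[Section 6.3]{PY}.

Every pencil with $k=3$ and $r=4$ gives equality in \eqref{E:main}. It is
natural to ask whether the pencils above are the only ones, up to a linear
change of coordinates. We do not pursue this here.

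\end{document}
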